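\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propos}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\St}{\operatorname{St}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title[Formal classes of CR-manifolds]{Finite-Dimensionality of Formal Classes of CR-Manifolds in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a real-analytic CR-manifold of arbitrary codimension which is minimal at some point. We prove that the germs formally equivalent to any given germ of $M$ are determined, up to holomorphic equivalence, by finitely many real numbers. These numbers are Stokes multipliers along a single complex line. For nowhere minimal manifolds the moduli can be infinite-dimensional.
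\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All CR-manifolds in this paper are germs at $0$ of real-analytic generic submanifolds of $\C^N$. A \emph{formal equivalence} $\hat H:M\to M'$ is an invertible formal map $(\C^N,0)\to(\C^N,0)$ which pulls back the defining ideal of $M'$ to that of $M$. The \emph{formal class} of $M$ consists of all germs formally equivalent to $M$. We ask how many holomorphic equivalence classes it contains.

For a Levi nondegenerate hypersurface there is only one, by Chern and Moser \cite{CM}. Following the work of Baouendi, Ebenfelt and Rothschild \cite{BER2}, this was extended to all manifolds minimal at the origin by Baouendi, Mir and Rothschild \cite{BMR}. It also holds at a generic point of any CR-manifold \cite{BRZ}, and for $1$-nonminimal hypersurfaces in $\C^2$ \cite{JL}. Kossovskiy and Shafikov \cite{KS} discovered that it fails in general. They found a one-parameter family of formally equivalent nonminimal hypersurfaces whose members are told apart by monodromy. Kossovskiy, Lamel and Stolovitch \cite{KLS} then proved that formal equivalences between Levi nonflat hypersurfaces in $\C^2$ are multisummable. Ebenfelt, Kossovskiy and Lamel \cite{EKL} constructed formal normal forms at generic nonminimal points in $\C^2$, and listed the description of the accompanying Stokes phenomenon as an open problem.

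In higher codimension the set of nonminimal points can be singular, and a formal equivalence can diverge in several variables at once. To our knowledge, no bound on the size of a formal class was known in this setting. Experience with nonlinear differential equations \cite{MR1} suggests functional moduli. We show that minimality at a single point rules them out.

Call $M$ \emph{generically minimal} if it is minimal at points arbitrarily close to $0$. A connected manifold which is minimal at one point has this property at each of its points. A \emph{marked germ} is a pair $(M',\hat H)$, where $\hat H:M\to M'$ is a formal equivalence. A family of germs $M_s$, with $s$ in a domain of $\R^q$, is \emph{analytic} if it has defining functions which are real-analytic in all variables, including $s$. For a family of marked germs we also ask that the Taylor coefficients of the markings be real-analytic in $s$.

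\medskip
\noindent\textbf{Theorem A.} {\itshape Let $M\subset\C^N$ be generically minimal, of any CR-dimension and codimension. There exist integers $d,K$ and a map $\St$ from the set of marked germs to $\R^d$ with the following properties.

\smallskip
\noindent{\rm(a)} If $\St(M',\hat H')=\St(M'',\hat H'')$, then $M'$ and $M''$ are holomorphically equivalent. The equivalence can be chosen to agree with $\hat H''\circ(\hat H')^{-1}$ to any given order.

\smallskip
\noindent{\rm(b)} $\St(M',\hat H)$ depends only on $M'$ and the $K$-jet of $\hat H$. It is real-analytic in any parameter on which these data depend analytically.

\smallskip
\noindent{\rm(c)} Every analytic family with $q>d$ parameters in the formal class of $M$ contains a $(q-d)$-dimensional subfamily of holomorphically equivalent germs.}
\medskip

No nondegeneracy is assumed, and there is no condition on the CR-orbits near $0$. If $M$ is holomorphically nondegenerate, the invariant describes the divergence exactly.

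\medskip
\noindent\textbf{Theorem B.} {\itshape Let $M$ be generically minimal and holomorphically nondegenerate. Then $\St(M',\hat H')=\St(M'',\hat H'')$ if and only if $\hat H''\circ(\hat H')^{-1}$ converges. Hence the holomorphic classes in the formal class of $M$ are the orbits of the formal stability group $\mathcal F(M,0)$ on the range of $\St$, and the stabilizer of $\St(M',\hat H)$ is isomorphic to $\operatorname{Aut}(M',0)$. The number $d$ is the irregularity of a meromorphic linear ODE, whose solutions are the infinitesimal automorphisms of the complexification of $M$ along a generic line.}
\medskip

The case $d=0$ gives convergence results at arbitrary nonminimal points. For two real-algebraic hypersurfaces in $\C^2$, the first of them was proved in \cite{KLS}.

\begin{corol}\label{cor}
Let $M$ be generically minimal. Suppose that $M$ is real-algebraic, or that it has no nonzero infinitesimal automorphisms at a generic point. Then every real-analytic germ formally equivalent to $M$ is holomorphically equivalent to it. If $M$ is holomorphically nondegenerate, all formal equivalences from $M$ to real-analytic germs converge.
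\end{corol}

The last theorem shows that minimality cannot be omitted, and that the finite-dimensional moduli problem of Theorem B can be obstructed.

\medskip
\noindent\textbf{Theorem C.} {\itshape {\rm(a)} There is a holomorphically nondegenerate, nowhere minimal $M\subset\C^3$ of codimension $2$ whose formal class contains, for every $q$, an analytic $q$-parameter family of pairwise holomorphically inequivalent germs.

\smallskip
\noindent{\rm(b)} There are a holomorphically nondegenerate, generically minimal $M\subset\C^7$ of codimension $3$, and two analytic one-parameter families of marked germs through $(M,\id)$, which are not the restrictions to the axes of any analytic two-parameter family of marked germs.}
\medskip

We do not determine the range of $\St$; see the questions at the end.

The main idea is to ignore the geometry of the nonminimal locus and to work in a thin horn around one complex line in the complexification. In the horn, equivalences satisfy a complete differential system which is singular only in the direction of the line. Thus a formal equivalence has sectorial realizations there. These differ by flat symmetries, and generic minimality forces the flat symmetries to form a finite-dimensional unipotent group. Finally, a formal power series which converges in the horn converges near the origin.

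Several ingredients come from earlier work. Meromorphic ODEs were brought into this problem in \cite{KS}, and multisummability in \cite{KLS}. Complete systems at nondegenerate points are due to Han \cite{Han}, Ebenfelt \cite{Eb}, and Kim and Zaitsev \cite{KZ}. Proposition \ref{stokes} adapts the theorems of Babbitt--Varadarajan \cite{BV} and Loday-Richaud \cite{LR} on linear equations. Stokes torsors of linear systems in several variables were studied by Teyssier \cite{Te}. The passage from the horn to the origin is the monomial case of a theorem of Gabrielov \cite{Ga}. The use of Artin's theorem in the degenerate case follows \cite{BMR}.

Section 2 collects the background. In Section 3 we derive the differential equations along a line. In Section 4 we construct $\St$ and prove Theorems A and B and the corollary. Section 5 contains the proof of Theorem C and some open questions.

\section{Preliminaries and background material}

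\subsection{Complexification and Segre chains}
We refer to \cite[Chapters X, XI]{BER} and \cite{BMR} for this subsection. Write $Z=(z,w)\in\C^n\times\C^k$, with $T_0M=\{\im w=0\}$, and $\zeta=(\chi,\tau)$. The complexification $\M\subset\C^{2N}$ of $M$ is given by either of the equations
$$\rho:=\tau-\bar Q(\chi,Z)=0,\qquad w=Q(z,\zeta).$$
It is invariant under $\sigma(Z,\zeta)=(\bar\zeta,\bar Z)$. The complexifications of $\re z,\im z,\re w$ give coordinates $x\in\C^{N+n}$ on $\M$ in which $\sigma(x)=\bar x$. We use the same coordinates on every $\M'$ tangent to $\M$. Objects attached to $\M'$ carry a prime.

In the coordinates $(Z,\chi)$ on $\M$ put $L_i=\partial/\partial\chi_i$ and $T_j=\partial/\partial Z_j$. In the coordinates $(\zeta,z)$ put $L_i^*=\partial/\partial z_i$ and $T_j^*=\partial/\partial\zeta_j$. A generically minimal $M$ is minimal outside a proper real-analytic subset. The minimality criterion states that, for some $m$ depending only on $k$ and every minimal point $p$, the \emph{Segre chain map}
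\begin{equation}\label{chain}
v_p(s_1,\dots,s_m)=\exp(s_1\cdot L)\circ\exp(s_2\cdot L^*)\circ\exp(s_3\cdot L)\circ\cdots(p),\qquad s_i\in\C^n,
\end{equation}
has generic rank $N+n$. Composition with a map of full generic rank is injective on formal power series.

Let $p_\alpha(Z)$ be the coefficients of the components of $\bar Q(\chi,Z)$, expanded in powers of $\chi$. Let $N_0$ be the generic rank of this family of functions. It is also the generic rank of the covectors $L^\beta\rho_Z$. The manifold $M$ is holomorphically nondegenerate if and only if $N_0=N$. A formal equivalence pulls back the span of the $dp'_\alpha$ to the span of the $dp_\alpha$; in particular it preserves $N_0$. The two defining equations of $\M'$, used in turn, give the following property:
\begin{equation}\label{leaf}
\begin{gathered}
\text{if $(H,H^*)$ maps $\M$ into $\M'$, then so does any $(H_1,H_1^*)$ such that}\\
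p'_\alpha(H_1)=p'_\alpha(H)\ \text{ and }\ \bar p'_\alpha(H_1^*)=\bar p'_\alpha(H^*)\ \text{ for all }\alpha.
\end{gathered}
\end{equation}

Permute the coordinates so that $Z=(Z^1,Z^2)\in\C^{N_0}\times\C^{N-N_0}$ and some minor $\Delta=\det(\partial p_{\alpha_i}/\partial Z^1_j)$ of order $N_0$ is not identically zero. Split $\zeta$ in the same way. The vector fields $\partial/\partial Z^2_j$ of the coordinate system $(p_{\alpha_1},\dots,p_{\alpha_{N_0}},Z^2)$ will be denoted by $Y_j$. They commute, they annihilate all the $p_\alpha$, and $\Delta Y_j$ is holomorphic.

\begin{dfn}
A \emph{local equivalence} $\M\to\M'$ is a biholomorphic germ at a point of $\M$ which sends $\M$ into $\M'$ and has the form
$$\Phi(Z,\zeta)=\bigl(Z^1+f(Z),\,Z^2,\ \zeta^1+f^*(\zeta),\,\zeta^2\bigr).$$
If $\M'=\M$ we call $\Phi$ a \emph{symmetry}. An \emph{infinitesimal symmetry} is a germ of a vector field $f(Z)\partial_{Z^1}+f^*(\zeta)\partial_{\zeta^1}$ tangent to $\M$.
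\end{dfn}

If $M$ is holomorphically nondegenerate, then $Z^2$ is absent. The infinitesimal symmetries at $p\in M$ then form the complexification of $\mathfrak{hol}(M,p)$.

\subsection{Linear equations with an irregular singularity}\label{linear}
Let $\dot P=A(t)P$ be a system of $r$ equations with $A$ meromorphic at $0$. A \emph{sector around} $\theta\in\R$ is a set $\{0<|t|<\varepsilon,\ |\arg t-\theta|<\varepsilon\}$. A function is \emph{flat} at $\theta$ if it is $O(|t|^j)$ for all $j$ on such a sector.

The formal solutions form an $r$-dimensional space $\hat\g=\bigoplus_\varphi\hat\g_\varphi$. The \emph{exponents} $\varphi$ are polynomials without constant term in a fractional power of $1/t$. An element of $\hat\g_\varphi$ is $e^\varphi$ times a finite sum of terms $t^\lambda(\log t)^j\hat u(t)$, with $\hat u$ a formal Puiseux series. If $\varphi=ct^{-\nu}+\cdots\ne0$, then $\nu=\deg\varphi$, and $\varphi$ has \emph{maximal decay} at $\theta$ when $ce^{-i\nu\theta}<0$. The \emph{irregularity} of the system is $\sum_\varphi\deg\varphi\cdot\dim\hat\g_\varphi$. A direction is \emph{singular} if an exponent, or a difference of two exponents, has maximal decay there. There are finitely many singular directions modulo $2\pi$.

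We use the following facts; see \cite{MR2} and \cite[Chapters 7, 8]{PS}.

\smallskip
$\bullet$ For nonsingular $\theta$, multisummation is an isomorphism $S_\theta$ of $\hat\g$ onto the space $\g_\theta$ of solutions on a sector around $\theta$. It is locally constant in $\theta$. For every $\theta$, the one-sided limits $S_{\theta\pm}\hat X$ are asymptotic to $\hat X$ on a sector around $\theta$. Summation commutes with sums, products, derivatives, complex conjugation and multiplication by meromorphic germs.

\smallskip
$\bullet$ The operator $S_{\theta+}^{-1}S_{\theta-}-\id$ maps $\hat\g_\varphi$ into the sum of those $\hat\g_\psi$ for which $\psi-\varphi$ has maximal decay at $\theta$.

\smallskip
$\bullet$ The solutions flat at $\theta$ form the image under $S_{\theta\pm}$ of the sum of those $\hat\g_\varphi$ for which $\varphi$ has maximal decay at a distance less than $\pi/(2\deg\varphi)$ from $\theta$. There is $\nu_0$ such that every solution which is $O(|t|^{\nu_0})$ on a sector around $\theta$ is flat at $\theta$.

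\smallskip
The next lemma is classical (compare \cite{Wa}). We include the proof because we need the uniformity of the bound.

\begin{lem}\label{inverse}
There is $c$ such that, for every $\theta$ and $\mu\ge0$, there are arbitrarily small sets $\Omega$, each containing a sector around $\theta$, with the following property. On holomorphic functions on $\Omega$, the operator $d/dt-A$ has a linear right inverse which is bounded from the norm $\sup|t^{-\mu-c}g|$ to the norm $\sup|t^{-\mu}g|$. The bound does not depend on $\Omega$.
\end{lem}

\begin{proof}
Near $\theta$ there is a fundamental matrix $F(t)\operatorname{diag}(e^{\varphi})$ with $F^{\pm1}=O(|t|^{-c/2})$. So it suffices to bound $\int^te^{\varphi(t)-\varphi(u)}g(u)\,du$ by $O(|t|^\nu)$ when $|g(u)|\le|u|^\nu$, $\nu\ge0$.

Put $t=e^{i\theta-\lambda}$ and $\Omega=\{|\im\lambda|\le\delta,\ \re\lambda\ge\lambda_0+|\im\lambda|/\varepsilon\}$. Here $\varepsilon$ is small, $\delta$ is small compared with $\varepsilon$, and $\lambda_0$ is large. The paths of integration, in the $\lambda$-plane, depend on the real part of the leading term of $\varphi$ at $\theta$.

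If this real part is positive, or $\varphi=0$, join $\lambda$ to $+\infty$ horizontally. If it is zero, go from $\lambda$ to the right with slope $\pm\varepsilon$ up to the edge of the strip on which $e^\varphi$ grows, and then follow that edge to $+\infty$. In both cases $\re\varphi(u)\ge\re\varphi(t)$ and $|u|\le|t|$ on the path. If the real part is negative, integrate along the segment from $\lambda_0$ to $\lambda$. Its slope is at most $\varepsilon$, so $|u|^\nu e^{-\re\varphi(u)}$ increases along it when $\lambda_0$ is large. All these paths lie in $\Omega$ and have bounded length in the $t$-plane, which gives the estimate. The integrals are holomorphic in $t$ by Cauchy's theorem.
\end{proof}

\subsection{Nonlinear equations}\label{nonlinear}
Let $F$ be holomorphic near the origin, and let $\hat V\in t\C[[t]]^j$ be a formal solution of $t^p\dot V=F(t,V)$. By Braaksma's theorem \cite{Br}, $\hat V$ is multisummable. Multisummation also commutes with substitution into convergent power series \cite{MR2,MaR}. We use only the following consequence. On a sector around any direction there is a solution $V(t)$, asymptotic to $\hat V$, such that $c(t,V(t))=0$ for every convergent series $c$ with $c(t,\hat V(t))=0$.

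\section{Meromorphic differential equations along a line}

In Sections 3 and 4, $M$ is generically minimal. For a local equivalence or an infinitesimal symmetry, let $U$ be the vector of partial derivatives of $f$ and $f^*$ of orders $0,\dots,\kappa$. We regard $U$ as a function on $\M$ and call it the \emph{jet}. The integer $\kappa$ is provided by the following proposition.

\begin{propos}\label{complete}
There is $\kappa$ such that, for every $\M'$ tangent to $\M$, the jets of local equivalences $\M\to\M'$ satisfy a system
\begin{equation}\label{system}
\delta'(x,U)\,dU=B'(x,U)\,dx
\end{equation}
as long as $(x,U)$ is small and $\delta'\ne0$. The scalar $\delta'$ and the matrix $B'$ are polynomials in $U$ and in finitely many derivatives of $\rho'$ evaluated at $\Phi$. The coefficients of these polynomials are holomorphic in $x$ and do not depend on $\M'$. For $\M'=\M$ we have $h(x):=\delta(x,0)\not\equiv0$ and $B(x,0)=0$.
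\end{propos}

\begin{proof}
Apply $L^\beta$ to the identity $\rho'\circ\Phi=0$, using $Lf=0$. This gives equations in $x$, $f$ and the derivatives of $f^*$ of order at most $|\beta|$. For $\Phi=\id$ and $\rho'=\rho$, their derivatives with respect to $f$ are the covectors $L^\beta\rho_{Z^1}$. Choose $N_0$ of the equations, say $R'=0$, with $|\beta|\le\ell$, for which these covectors are generically independent. Put $\delta_1'=\det(\partial R'/\partial f)$. Exchanging $Z$ and $\zeta$ gives $\delta_2'$.

For $j\ge\ell$ let $\mathcal A_j$ be the ring generated by the holomorphic functions of $x$, the derivatives of $\rho'$ at $\Phi$, the components of $f$, the derivatives of $f^*$ of order at most $j$, and $1/\delta_1'$. The fields $L^*_i$ annihilate $f^*$ and its derivatives. Applying them to $R'=0$ and using Cramer's rule, we get $L_i^*f\in\mathcal A_\ell$. So each $\mathcal A_j$ is stable under $L^*$. Applying the $T_j$ repeatedly to $R'=0$ gives $\partial^\alpha f\in\mathcal A_{\ell+|\alpha|}$. Therefore $L_i^*\partial^\alpha f\in\mathcal A_{\ell+|\alpha|}$.

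For $i,j\ge\ell$ let $\mathcal B_{i,j}$ be generated by $\mathcal A_j$, the derivatives of $f$ of order at most $i$, and $1/\delta_2'$. We have shown that $\mathcal B_{i,j}$ is stable under $L^*$ if $j\ge i+\ell$. By symmetry it is stable under $L$ if $i\ge j+\ell$. Consider the operators
$$W_\beta=\cdots L^{\beta_3}(L^*)^{\beta_2}L^{\beta_1},$$
with $m$ blocks of arbitrary lengths. It follows that $W_\beta f$ and $W_\beta f^*$ belong to $\mathcal B_{\kappa,\kappa}$, where $\kappa=(m+1)\ell$.

We claim that every differential operator $\mathcal D$ on $\M$ is a finite combination of the $W_\beta$ with meromorphic coefficients. By Baire's theorem there is a minimal point $p\in M$ at which every finite subfamily of $\{\mathcal D,W_\beta\}$ has its generic rank. Up to factorials, the numbers $(W_\beta F)(p)$ are the Taylor coefficients of $F\circ v_p$. By the minimality criterion, they all vanish only if the formal series $F$ is zero. So the functionals $F\mapsto(W_\beta F)(p)$ span all finite order functionals at $p$. The claim follows from the choice of $p$.

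Apply the claim to $T^\alpha$ and $(T^*)^\alpha$ with $|\alpha|=\kappa+1$. It shows that the derivatives of $f,f^*$ of order $\kappa+1$ lie in $h_1(x)^{-1}\mathcal B_{\kappa,\kappa}$, for some $h_1\not\equiv0$ independent of $\M'$. This gives \eqref{system}, with $\delta'=h_1\cdot(\delta_1'\delta_2')^j$ for some $j$. Finally, $B(x,0)=0$ because the identity is a symmetry.
\end{proof}

The proof uses only differentiation and linear algebra. So it also applies to formal solutions on which $\delta'$ is invertible.

Multiplying \eqref{system} by a function of $x$, we may assume that $h$ is divisible by $\Delta(Z)\bar\Delta(\zeta)$. Choose a real line through $0$ in the $x$-space on which $h\not\equiv0$ and which is not contained in the nonminimal locus. After a real linear change, $x=(t,y)$ and the line is $\{y=0\}$. We complexify the line, and write $t$ for its point $(t,0)$. Let $b-2$ be the order of vanishing of $h(t,0)$.

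\smallskip
\noindent\emph{Convention.} From now on $\rho'-\rho$ vanishes to order $K$ at the origin. The letter $a$ denotes positive constants which may change from line to line. These constants, and the exponents $\mu_0,\mu_1,\mu$ below, depend only on $M$ and the line. The integer $K$ is large compared with all of them. Estimates hold for small $|t|$. The bound on $|t|$ and the implied constants may depend on $\M'$, locally uniformly in analytic families.
\smallskip

Substitute $x=(t,0)+t^b\xi$ and $U=t^bV$, with $|\xi|\le1$ and $|V|\le2$. Then $\delta'$ is $t^{b-2}$ times a unit, and $B'$ is divisible by $t^b$. Hence $B'/\delta'=t^2F'(t,\xi,V)$, where $F'$ is holomorphic, $F'=F+O(t^{K-a})$ and $F(t,\xi,0)=0$. Let $\Psi'(t,V,\xi)$ be the value at $\lambda=1$ of the solution of
$$\frac{d\tilde V}{d\lambda}=t^2F'(t,\lambda\xi,\tilde V)\,\xi,\qquad\tilde V(0)=V.$$
It is holomorphic for $|t|<\varepsilon$, $|V|<1$, $|\xi|<1$, including $t=0$. By \eqref{system}, a local equivalence at $t\ne0$ with jet $t^bV$, $|V|<1$, satisfies
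\begin{equation}\label{ball}
U\bigl((t,0)+t^b\xi\bigr)=t^b\Psi'(t,V,\xi).
\end{equation}
So it is determined by its jet, and it extends to the ball $\mathbb B_t$ of radius $|t|^b$ about $t$. Along the line, $V=t^{-b}U$ solves
\begin{equation}\label{axis}
\dot V=t^{2-b}F'_1(t,0,V)-bV/t,
\end{equation}
where $F_1'$ is the first column of $F'$.

\begin{lem}\label{constraints}
There are functions $c_j'(t,V)$, $j\in\mathbb N$, holomorphic for $|t|<\varepsilon$, $|V|<1$, such that for $t\neq0$ the vector $t^bV$ is the jet of a local equivalence at $t$ if and only if all $c'_j(t,V)$ vanish. We have $c'_j=c_j+O(t^{K-a})$ and $c_j(t,0)=0$. The jets of the infinitesimal symmetries at $t$ form the common kernel of the differentials $d_Vc_j(t,0)$.
\end{lem}

\begin{proof}
Given $(t,V)$, define functions $f,f^*$ on $\mathbb B_t$ by the components of order zero in \eqref{ball}. They give a local equivalence with jet $t^bV$ if and only if $Lf=0$, $L^*f^*=0$, $\rho'\circ\Phi=0$, and the values of $T^\alpha f$ and $(T^*)^\alpha f^*$ at $t$ are the components of $t^bV$. Multiply these equations by $t^{b\kappa}$ and take their Taylor coefficients in $\xi$. This defines the $c_j'$.

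The flow of an infinitesimal symmetry consists of symmetries. So its jet satisfies the linearization at $U=0$ of \eqref{system}, and hence that of \eqref{ball}. The linearizations of the equations above are the equations of infinitesimal symmetries. This proves the last statement.
\end{proof}

The linear forms $d_Vc_j(t,0)$ have a certain rank over the field of meromorphic germs in $t$; let $r$ be their corank. Choose a set $J$ of indices and a vector $P$ of $r$ components of $U$ such that $P$ and the forms with $j\in J$ are a basis over this field. For small $t\neq0$, an infinitesimal symmetry $X$ at $t$ is determined by $P(X)$, which is arbitrary. Moreover $U(X)=\Gamma(t)P(X)$, with $\Gamma$ meromorphic. The linearization of \eqref{axis} becomes a meromorphic system
\begin{equation}\label{symm}
\dot P=A(t)P.
\end{equation}
We call it the \emph{symmetry equation} of $M$. Its solutions are the infinitesimal symmetries along the line. The linearization of \eqref{ball} also shows that $\sup_{\mathbb B_t}|U(X)|\le2|U(X)(t)|$.

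\begin{lem}\label{graph}
There are $\mu_0$ and $\mu_1$ with the following properties.

\smallskip
\noindent{\rm(i)} There is a holomorphic map
$$\Upsilon'(t,P)=\Gamma(t)P+O\bigl(|t|^{-a}|P|^2+|t|^{K-a}\bigr),\qquad 0<|t|<\varepsilon,\quad|P|<|t|^{\mu_0},$$
such that every local equivalence at $t$ with $|U|<|t|^{\mu_0}$ satisfies $U=\Upsilon'(t,P)$. It depends analytically on parameters if $\M'$ does.

\smallskip
\noindent{\rm(ii)} If such local equivalences exist for all $t$ in a nonempty open set, then every $\Upsilon'(t,P)$ is the jet of a local equivalence at $t$.

\smallskip
\noindent{\rm(iii)} Let $g$ be a symmetry defined along a sector, with $U(g)=O(|t|^{\mu_1})$. Then $g=\exp X$ for a unique infinitesimal symmetry $X$ with $|P(X)|\le2|P(g)|$ near the vertex.
\end{lem}

\begin{proof}
(i) The map $U\mapsto\bigl(P,(c_j'(t,t^{-b}U))_{j\in J}\bigr)$ is the sum of a linear isomorphism, whose inverse is $O(|t|^{-a})$, and an error $O(|t|^{-a}|U|^2+|t|^{K-a})$. By the inverse function theorem, it is injective on a ball whose radius is a fixed power of $|t|$. The image of this ball contains the ball of radius $|t|^{\mu_0}$, if $\mu_0$ is large. Let $\Upsilon'(t,P)$ be the preimage of $(P,0)$.

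(ii) Let $\Phi$ be such an equivalence at $t$. The map $X\mapsto U(\Phi\circ\exp X)(t)$ is an immersion at $X=0$, because $d\Phi$ is invertible and $X$ is determined by its jet. By (i), its image lies in the $r$-dimensional graph of $\Upsilon'(t,\cdot)$, so it is open there. Thus the functions $c_j'(t,t^{-b}\Upsilon'(t,P))$ vanish on an open set of $P$, hence for all $P$. This holds for an open set of $t$, hence for all $t$.

(iii) Fix $t$, and let $|P(X)(t)|\le|t|^{\mu_1-1}$ with $\mu_1$ large. Then $\exp X$ is defined on half of $\mathbb B_t$, and Cauchy's estimates give
$$U(\exp X)(t)=U(X)(t)+O\bigl(|t|^{-a}|P(X)(t)|^2\bigr).$$
So the holomorphic map $P(X)(t)\mapsto P(\exp X)(t)$ is injective on the ball of radius $\frac12|t|^{\mu_1-1}$. It takes the value $P(g)(t)$ at some $X_t$ with $|P(X_t)(t)|\le2|P(g)(t)|$. By (i) and \eqref{ball}, $g=\exp X_t$ as germs at $t$. This equality persists at nearby points of the line. By the injectivity, $X_t$ is locally independent of $t$.
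\end{proof}

\section{Stokes invariants of formally equivalent CR-manifolds}

\subsection{Sectorial equivalences}
We \emph{normalize} a marked germ $(M',\hat H)$ by applying the inverse of the Taylor polynomial of $\hat H$ of degree $K$. Then $\hat H$ agrees with the identity to order $K$, and the convention of Section 3 holds. In this section all marked germs are normalized.

A \emph{horn} over a sector $S$ is a set $\{x=(t,t^b\eta):t\in S,\ |\eta|<\varepsilon\}$. Asymptotic expansions on a horn are taken in powers of $t$, uniformly in $\eta$. Every formal series in $x$ gives an element of $\C[\eta][[t]]$.

We first correct $\hat H$ so that it preserves $Z^2$. Put
\begin{equation}\label{tilde}
\tilde H(Z)=\exp\Bigl(\sum_j\lambda_jY_j'\Bigr)\bigl(\hat H(Z)\bigr),\qquad\text{evaluated at }\lambda=Z^2-\hat H^2(Z).
\end{equation}
On the horn, $\Delta'\circ\hat H$ is a power of $t$ times a unit, and $\lambda=O(t^K)$. The coefficient of $\lambda^\beta$ in the flow has a pole of order at most $a|\beta|$ in $t$. So $\tilde H$ is a well-defined element of $\C[\eta][[t]]^N$, equal to $Z+O(t^{K-a})$. It is annihilated by $L$, and $\tilde H^2=Z^2$. Every formal first integral of the $Y_j'$ takes the same value on $\tilde H$ and on $\hat H$.

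By \eqref{leaf}, $\tilde H$ and its conjugate form a formal solution $\tilde\Phi$ of the equations for local equivalences $\M\to\M'$. It commutes with $\sigma$. If $M$ is holomorphically nondegenerate, $\tilde\Phi$ is simply the complexification of $\hat H$.

\begin{dfn}
Let $\T_\theta=\T_\theta(M',\hat H)$ be the set of germs, on horns over sectors around $\theta$, of maps which are local equivalences $\M\to\M'$ at each point and are asymptotic to $\tilde\Phi$. These sets are the stalks of a sheaf $\T$ on the circle of directions. For $(M,\id)$ we obtain a sheaf of groups $\Lambda$.
\end{dfn}

We use the notation of Subsection \ref{linear} for the symmetry equation \eqref{symm}. The vector $P([X,Y])$ is a bilinear function of $P(X)$ and $P(Y)$ with meromorphic coefficients. Hence $\hat\g$ is a Lie algebra with $[\hat\g_\varphi,\hat\g_\psi]\subset\hat\g_{\varphi+\psi}$, and the maps $S_{\theta\pm}$ are Lie algebra isomorphisms. Let $\n_\theta\subset\g_\theta$ be the subalgebra of flat solutions. It is graded by finitely many exponents, and $\re\varphi(\varepsilon e^{i\theta})<0$ for all of them when $\varepsilon$ is small. So $\n_\theta$ is nilpotent.

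\begin{propos}\label{torsor}
The group $\Lambda_\theta$ is the unipotent group $\exp\n_\theta$, and $\T$ is a $\Lambda$-torsor.
\end{propos}

\begin{proof}
If $X\in\n_\theta$, then $X$ is flat on a horn and $\exp X\in\Lambda_\theta$. By Lemma \ref{graph}(iii), $\exp:\n_\theta\to\Lambda_\theta$ is bijective. The Campbell--Hausdorff formula for $\exp\lambda X\circ\exp\lambda Y$ is a finite sum and holds for small $\lambda$. It holds for $\lambda=1$ by analytic continuation.

Let $t^b\hat V(t)$ be the jet of $\tilde\Phi$ along the line. The derivations of \eqref{ball}, \eqref{axis} and Lemma \ref{constraints} apply to $\tilde\Phi$. Thus $\hat V$ solves \eqref{axis}, it satisfies $c'_j(t,\hat V)=0$ for all $j$, and $\tilde\Phi$ is recovered from $\hat V$ by \eqref{ball}.

By Subsection \ref{nonlinear}, on a sector around $\theta$ there is a solution $V(t)$ of \eqref{axis} which is asymptotic to $\hat V$ and satisfies all the equations $c_j'=0$. Each $t^bV(t)$ is the jet of a local equivalence. These equivalences are analytic continuations of one another, because their jets solve \eqref{axis}. By \eqref{ball} they define a map on a horn which is asymptotic to $\tilde\Phi$. So $\T_\theta\ne\emptyset$.

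In the coordinates $(t,\eta)$, every element of $\T_\theta$ is $\id+O(t^{K-a})$. It can therefore be inverted on a smaller horn. If $\Phi_1,\Phi_2\in\T_\theta$, then $\Phi_1^{-1}\circ\Phi_2\in\Lambda_\theta$.
\end{proof}

\subsection{Stokes multipliers}
For a singular direction $\theta$, let $\s_\theta\subset\n_\theta$ be the image under $S_{\theta\pm}$ of the sum of the $\hat\g_\varphi$ with maximal decay at $\theta$. The proof below shows that it is a subalgebra which does not depend on the sign. An exponent of degree $\nu$ has, on average, $\nu$ directions of maximal decay per turn. Hence
$$d:=\sum_{0\le\theta<2\pi}\dim_\C\s_\theta$$
is the irregularity of \eqref{symm}.

\begin{propos}\label{stokes}
Let $\mathcal R$ be a commutative $\C$-algebra and let $\T$ be a torsor under $\exp(\n\otimes\mathcal R)$. There is a unique family of sections of $\T$ over the closed arcs between consecutive singular directions such that, at each singular $\theta$, the two adjacent sections satisfy
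$$\Phi_{\theta-}^{-1}\Phi_{\theta+}\in\exp(\s_\theta\otimes\mathcal R).$$
\end{propos}

\begin{proof}
We omit $\mathcal R$ from the notation. The idea is to shrink the arcs on which the exponents decay down to their midpoints.

For each of the finitely many degrees $\nu$ of exponents and their differences, fix $\alpha_\nu,\beta_\nu\in(0,\pi/2\nu]$. Call $\varphi$ of degree $\nu$ \emph{active} at $\theta$ if $\theta_0-\alpha_\nu<\theta<\theta_0+\beta_\nu$ for some direction $\theta_0$ of maximal decay of $\varphi$. This says that the leading coefficient of $\varphi$ lies in an open convex cone depending on $\nu$ and $\theta$. So a sum of two active polynomials is active. Polynomials with maximal decay at $\theta$ are active at $\theta$. It follows that the sum of the $\hat\g_\varphi$ active at $\theta$ is a subalgebra which is preserved by $S_{\theta+}^{-1}S_{\theta-}$. Its images under $S_{\theta\pm}$ are the stalks of a sheaf of Lie algebras $\n^{\alpha,\beta}\subset\n$.

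For the largest values of the parameters this sheaf is $\n$. If all the parameters equal a small $\varepsilon$, it is the constant sheaf $\s_\theta$ on $(\theta-\varepsilon,\theta+\varepsilon)$ for each singular $\theta$, and it is zero elsewhere. A torsor under the corresponding sheaf of groups has a unique section on each complementary arc, and this section extends over the two neighbouring intervals. So the families in the statement correspond bijectively to the reductions of $\T$ to this smallest sheaf of groups. We must show that there is exactly one reduction.

We pass from the largest sheaf to the smallest in finitely many steps. In each step one parameter decreases slightly, say $\beta_\nu$ from $\beta'$ to $\beta$. Take the step so small that the arcs $I=[\theta_0+\beta,\theta_0+\beta')$, for singular $\theta_0$, have disjoint closures on the circle. Let $\mathfrak a\subset\mathfrak a'$ be the two sheaves of Lie algebras. They coincide off these arcs. On $I$, the quotient $\mathfrak a'/\mathfrak a$ is the sum of the $\hat\g_\varphi$ of degree $\nu$ with maximal decay at $\theta_0$. Thus, for $\theta\in I$ and $\theta'\in I$ close to $\theta$,
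$$\mathfrak a'_\theta\cap\mathfrak a_{\theta'}=\mathfrak a_\theta,\qquad\mathfrak a'_\theta+\mathfrak a_{\theta'}=\mathfrak a'_{\theta'}.$$

If a nilpotent Lie algebra is the sum of two subalgebras, then its group is the product of the two subgroups. Indeed, by induction this holds modulo the last term of the lower central series. A central element is a sum of two commuting elements, one from each subalgebra, so it can be absorbed into the two factors.

Consequently the map $\exp\mathfrak a'_\theta/\exp\mathfrak a_\theta\to\exp\mathfrak a'_{\theta'}/\exp\mathfrak a_{\theta'}$ is bijective. So for any torsor $\T'$ under $\exp\mathfrak a'$, the quotient sheaf $\T'/\exp\mathfrak a$ is locally constant on each $I$ and has one-point stalks elsewhere. It has exactly one global section: the unique germ at the missing endpoint of $I$ extends uniquely over $I$. Its sections are the reductions of $\T'$ to $\exp\mathfrak a$. This proves the proposition.
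\end{proof}

Apply the proposition with $\mathcal R=\C$ to $\T(M',\hat H)$, and write
$$\Phi_{\theta-}^{-1}\circ\Phi_{\theta+}=\exp X_\theta,\qquad X_\theta\in\s_\theta.$$
Conjugation by $\sigma$ maps $\T_\theta$ to $\T_{-\theta}$, and it maps $\s_\theta$ antilinearly onto $\s_{-\theta}$. By uniqueness, $\sigma\Phi_{\theta\pm}\sigma=\Phi_{(-\theta)\mp}$. Hence $X_{-\theta}=-\sigma_*X_\theta$. These equations define a real form of $\bigoplus\s_\theta$, which we identify with $\R^d$.

\begin{dfn}
The \emph{Stokes invariant} of a marked germ is the collection $\St=(X_\theta)\in\R^d$ attached to its normalization.
\end{dfn}

\begin{propos}\label{param}
The invariant $\St$ has property {\rm(b)} of Theorem A.
\end{propos}

\begin{proof}
Let $(M_s,\hat H_s)$ be given, with $M_s$ and the $K$-jet of $\hat H_s$ analytic in $s$ near $s_0$. The normalized manifolds $\M_s$ form an analytic family. We construct sections of $\T(M_s,\hat H_s)$ which depend only on $\M_s$ and are analytic in $s$.

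By Proposition \ref{torsor}, Lemma \ref{graph}(ii) applies to each $\M_s$. Substituting $U=\Upsilon_s(t,P)$ in \eqref{axis}, we obtain an equation
\begin{equation}\label{reduced}
\dot P=A(t)P+E(t,P,s),\qquad E=O\bigl(|t|^{-a}|P|^2+|t|^{K-a}\bigr),
\end{equation}
which is holomorphic for complex $s$ near $s_0$. For real $s$, each of its solutions with $|P|<|t|^{\mu_0}$ defines a local equivalence $\M\to\M_s$ along the line.

Fix $\theta$ and a large $\mu$. Let $\mathcal I$ be the right inverse from Lemma \ref{inverse}. For $|P|\le|t|^\mu$ we have $E=O(|t|^{\mu+c+1})$ and, by Cauchy's estimates, $\partial_PE=O(|t|^{c+1})$. So if $\Omega$ is small, $P\mapsto\mathcal I E(t,P,s)$ is a contraction of the set of holomorphic functions on $\Omega$ with $|P|\le|t|^\mu$. Its fixed point is holomorphic in $s$ and solves \eqref{reduced}. It gives an equivalence $\Phi_s$ on a horn, with $U(\Phi_s)=O(|t|^{\mu-a})$.

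Take any $\Phi\in\T_\theta(M_s,\hat H_s)$. The jet of the symmetry $\Phi^{-1}\circ\Phi_s$ is $O(|t|^{\mu-a})$. By Lemma \ref{graph}(iii), this symmetry is $\exp X$ with $P(X)=O(|t|^{\mu-a})$. We may assume $\mu-a\ge\nu_0$, and then $X$ is flat. Therefore $\Phi_s\in\T_\theta(M_s,\hat H_s)$. In particular the torsor, and hence $\St$, depends only on $\M_s$.

Cover the circle by finitely many arcs carrying such sections $\Phi_{s,i}$. On the overlaps, $\Phi_{s,i}^{-1}\circ\Phi_{s,j}=\exp X_{ij}(s)$. The element $X_{ij}(s)$ is analytic in $s$, since the proof of Lemma \ref{graph}(iii) obtains it from the jets at one fixed $t$ by the inverse function theorem. So these transition maps define a torsor under $\exp(\n\otimes\mathcal R)$, where $\mathcal R$ is the ring of analytic germs at $s_0$. Apply Proposition \ref{stokes} to it and specialize $s$. By uniqueness, the resulting analytic functions $X_\theta(s)$ are the Stokes multipliers of $(M_s,\hat H_s)$.
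\end{proof}

\subsection{Proofs of the main results}
We need one elementary observation:
\begin{equation}\label{horn}
\text{if $\hat F\in\C[[t,y]]$ and $\hat F(t,t^b\eta)$ converges, then $\hat F$ converges.}
\end{equation}
Indeed, the coefficient of $t^jy^\alpha$ in $\hat F$ is the coefficient of $t^{j+b|\alpha|}\eta^\alpha$ in the second series.

\begin{proof}[Proof of Theorem A]
(a) Suppose that two normalized marked germs have the same invariant. Put $\hat G=\hat H''\circ(\hat H')^{-1}$, and let $\Phi'_{\theta\pm}$, $\Phi''_{\theta\pm}$ be the sections from Proposition \ref{stokes}. Their transition maps coincide. So the maps $\Phi''_{\theta\pm}\circ(\Phi'_{\theta\pm})^{-1}$ glue to a single-valued map on a horn in $\M'$ over a whole punctured disc. Let $G$ be its $Z$-component. As a function of $(t,\eta)$ it is bounded, so it is holomorphic at $t=0$. Its Taylor series satisfies $G\circ\tilde\Phi'=\tilde H''$.

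For each $\alpha$, the series $p''_\alpha\circ\hat G$ is a formal first integral of the fields $Y'_j$. By the properties of \eqref{tilde},
$$p''_\alpha\circ\hat G\circ\tilde H'=p''_\alpha\circ\hat G\circ\hat H'=p''_\alpha\circ\hat H''=p''_\alpha\circ\tilde H''=p''_\alpha\circ G\circ\tilde\Phi'.$$
The substitution $\tilde\Phi'$ is invertible on the horn. So there $p''_\alpha\circ\hat G$ equals the convergent series $p''_\alpha\circ G$. By \eqref{horn}, $p''_\alpha\circ\hat G$ converges as a series on $\M'$. Since $Z:\M'\to\C^N$ is a submersion, it converges as a series in $Z$.

Consider the analytic equations $p_\alpha''(G_1)=(p''_\alpha\circ\hat G)(Z)$ for an unknown map $G_1(Z)$. By Noetherianity, finitely many of them imply the rest. They have the formal solution $\hat G$. Artin's theorem \cite{Ar} gives a convergent solution $G_1$ which agrees with $\hat G$ to any prescribed order. By \eqref{leaf}, $G_1$ maps $M'$ into $M''$.

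(b) This is Proposition \ref{param}.

(c) Let $\mathcal G_j$ be the real algebraic group of invertible $j$-jets which preserve $M$ to order $j$. For fixed $i$, the images of $\mathcal G_j$ in $\mathcal G_i$ form a decreasing sequence of Lie groups with finitely many components, so they stabilize. The stable images for different $i$ map onto one another. Hence their elements are jets of formal automorphisms of $M$. Choose $j$ so that the image of $\mathcal G_j$ in $\mathcal G_K$ is the stable one.

The pairs $(s,g)$, where $g$ is an invertible $j$-jet sending $M$ to $M_s$ to order $j$, form a real-analytic set which projects onto the parameter domain. By Sard's theorem, applied to its strata, it has an analytic section $g(s)$ over a nonempty open set. The jet $g(s)$ differs from the $j$-jet of a marking of $M_s$ by an element of $\mathcal G_j$. So its $K$-jet is the $K$-jet of a marking. By (b), $\St$ is now an analytic map from an open subset of $\R^q$ to $\R^d$. Near a point of maximal rank its fibres have dimension at least $q-d$. By (a), each fibre consists of holomorphically equivalent germs.
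\end{proof}

\begin{proof}[Proof of Theorem B]
Here $\tilde H=\hat H$. If the invariants are equal, then the map $G$ in the preceding proof has Taylor series $\hat G(t,t^b\eta)$. By \eqref{horn}, $\hat G$ converges. Conversely, if $\hat G$ converges, composition with its complexification is an isomorphism of the two torsors. So the invariants are equal.

Thus the range of $\St$ is the set of marked germs modulo biholomorphisms. The group $\mathcal F(M,0)$ acts on it by $\hat H\mapsto\hat H\circ\hat F$, and any two markings of the same germ differ in this way. The element $\hat F$ fixes the class of $(M',\hat H)$ exactly when $\hat H\circ\hat F\circ\hat H^{-1}$ converges. This gives the statements on orbits and stabilizers. The formula for $d$ was obtained in Subsection 4.2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorems A and B, it suffices to show that $d=0$. If there are no infinitesimal automorphisms at a generic point, then $r=0$ and $d=0$.

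Let $M$ be real-algebraic. We use the Segre set argument of \cite{BER1}. Take a real point $p$ of the line at which $h\ne0$ and $M$ is minimal, and an infinitesimal symmetry $(f,f^*)$ at $p$. Linearize the equations $R'=0$ from the proof of Proposition \ref{complete}, and differentiate them. We find that, for $(Z,\zeta)\in\M$ near $p$, each derivative of $f$ at $Z$ is a linear combination of finitely many derivatives of $f^*$ at $\zeta$, with algebraic coefficients. The same holds with $f$ and $f^*$ exchanged. Iterating along the chain \eqref{chain}, we see that $f\circ v_p$ and $f^*\circ v_p$ are algebraic. The map $v_p$ is algebraic and has full generic rank, so $f$ and $f^*$ are algebraic. Thus all solutions of \eqref{symm} are algebraic functions of $t$. All exponents are therefore zero, and $d=0$.
\end{proof}

\section{CR-manifolds with functional and with obstructed moduli}

Both examples come from one construction. Let $\mathcal Q$ be a real-analytic generic germ, and let $\Xi_1,\dots,\Xi_l$ be commuting infinitesimal automorphisms of $\mathcal Q$ which vanish at $0$. Put
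$$M(\Xi)=\Bigl\{\Bigl(z,\ \exp\bigl(i\textstyle\sum_j|z_j|^2\,\Xi_j\bigr)(q)\Bigr):\ z\in\C^l,\ q\in\mathcal Q\Bigr\}.$$
This is a real-analytic generic germ. A formal automorphism of $\mathcal Q$ which conjugates $\Xi$ to $\Xi'$, multiplied by the identity in $z$, is a formal equivalence $M(\Xi)\to M(\Xi')$.

\begin{proof}[Proof of statement (a) of Theorem C]
Let $\mathcal Q=\R^2\subset\C^2_{w,y}$. For $c_2=1$ and $(c_3,\dots,c_{q+2})\in\R^q$, let
$$\Xi_c=w^2\partial_w+\Bigl(y+w^2\sum_{j=2}^{q+2}c_jy^j\Bigr)\partial_y.$$
Where $w\ne0$, the field $\Xi_c$ can be straightened by a real map. So at a generic point $M(\Xi_c)\subset\C^3$ is equivalent to $\{\im W=|z|^2\}\times\R$. It is therefore holomorphically nondegenerate and nowhere minimal.

The operators $w^2d/dw+j-1$ are invertible on $\R[[w]]$ for $j\ge2$. Hence a real formal map $y\mapsto y+\sum_{j\ge2}\hat u_j(w)y^j$ conjugates $\Xi_c$ to $w^2\partial_w+y\partial_y$. So all the $M(\Xi_c)$, for all $q$, lie in one formal class.

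The complex spans of the generic CR-orbits of $M(\Xi_c)$ are the leaves of the foliation generated by $\partial_z$ and $\Xi_c$. A holomorphic equivalence $M(\Xi_c)\to M(\Xi_{c'})$ must respect these foliations, and hence their common singular set $\{w=y=0\}$. Restricting it to $\{z=0\}$ and projecting, we obtain an orbital equivalence of the saddle-nodes $\Xi_c$ and $\Xi_{c'}$.

By the theorem of Martinet and Ramis \cite{MR1}, their moduli are then conjugate by a linear map. The modulus of $\Xi_c$ is the transition map $Y+\sum_{j\ge2}\phi_j(c)Y^j$ between the sectorial first integrals asymptotic to $e^{1/w}(y+\sum\hat u_jy^j)$. The coefficient $\phi_j$ depends only on $c_2,\dots,c_j$. It is affine in $c_j$, with slope
$$\pm\oint e^{-(j-1)/w}\,dw=\mp2\pi i\,(j-1)\ne0.$$
Since $\phi_2(c)=\phi_2(c')\ne0$, the linear map is the identity. Then $c=c'$ by induction on $j$.
\end{proof}

\begin{proof}[Proof of statement (b) of Theorem C]
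The quadric $\mathcal Q_0=\{\im y_3=2\re(y_1\bar y_2)\}\subset\C^3$ has the infinitesimal automorphisms
$$D_j=y_j\partial_{y_j}+y_3\partial_{y_3}\ \ (j=1,2),\qquad A_1=\partial_{y_1}+2iy_2\partial_{y_3},\qquad A_2=i\partial_{y_2}+2y_1\partial_{y_3}.$$
They satisfy $[D_1,D_2]=0$, $[D_i,A_j]=-\delta_{ij}A_j$ and $[A_1,A_2]=4\partial_{y_3}$. Let
$$\mathcal Q=\R^2\times\mathcal Q_0\subset\C^2_w\times\C^3_y,\qquad\Xi_j=w_j^2\partial_{w_j}+D_j,\qquad M=M(\Xi_1,\Xi_2)\subset\C^7.$$
For $j=1,2$, define the $j$-th family by replacing $\Xi_j$ with $\Xi_j+sw_j^2A_j$, $s\in\R$, and keeping the other field. It is marked by $\exp(s\hat u(w_j)A_j)$, where $\hat u\in\R[[w]]$ solves $w^2\,d\hat u/dw-\hat u=w^2$.

For $w_1w_2\ne0$, the two fields of the $j$-th family are straightened by
\begin{equation}\label{develop}
W_i=-1/w_i,\qquad Y=\exp\bigl(-sI(w_j)A_j\bigr)\circ\exp(-W_1D_1-W_2D_2)(y),
\end{equation}
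where $I(w)=\int e^{1/w}dw$. This map sends the manifold locally onto the nondegenerate quadric
$$\{\im W_1=|z_1|^2\}\times\{\im W_2=|z_2|^2\}\times\mathcal Q_0.$$
So $M$ is generically minimal and holomorphically nondegenerate. Let $\mathfrak q$ be the complexified algebra of infinitesimal automorphisms of this quadric; it consists of polynomial vector fields. By \eqref{develop}, the infinitesimal symmetries in the $j$-th family form a local system with fibre $\mathfrak q$. Since $I$ has period $2\pi i$, its monodromy around $w_j=0$ is $\exp(\pm2\pi is\operatorname{ad}A_j)$. Its monodromy around the other divisor is trivial.

Suppose that both families are contained in an analytic family of marked germs $M_s$, $s=(s_1,s_2)$. Choose a small torus $\{|x_i|=\varepsilon_i\}$ in $\M$ on which one monomial of $h$ dominates all the others, so that $h\ne0$ on it. On $\M$, each $w_j$ is a unit times the complexification of $\re w_j$. So, in the original coordinates $x$ of Subsection 2.1, the torus carries commuting loops $\gamma_1,\gamma_2$, where $\gamma_j$ winds once around $w_j=0$ and not around the other divisor. Join the loops, by one path in $\{hw_1w_2\ne0\}$, to a point $t_0$ of the line of Section 3.

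By Lemma \ref{graph}(ii), $\Upsilon_s(t_0,0)$ is the jet of a local equivalence from $\M$ to the normalization of $\M_s$. Undoing the normalization, we get local equivalences $\Phi_s:\M\to\M_s$ at $t_0$, analytic in $s$, with $\Phi_0=\id$. For small $s$, the system \eqref{system} continues $\Phi_s$ along the path and the torus, analytically in $s$. Thus the infinitesimal symmetries of $\M_s$ form a local system there. Its monodromy operators $m_1(s),m_2(s)$ are analytic in $s$ and commute. Their restrictions to the axes are conjugate to the operators found above, by maps analytic in $s$ and equal to the identity at $s=0$. Therefore
$$m_j(s)=\id+s_j\bigl(\pm2\pi i\operatorname{ad}A_j+O(|s|)\bigr).$$
The coefficient of $s_1s_2$ in $m_1m_2-m_2m_1$ gives $\operatorname{ad}[A_1,A_2]=0$ on $\mathfrak q$. But $[\partial_{y_3},D_1]\ne0$. This contradiction proves the statement.
\end{proof}

We end with two questions which the paper leaves open. Theorem B embeds the set of marked germs, modulo biholomorphisms, in $\R^d$. Theorem C(b) shows that one cannot in general expect a universal family over a smooth base.

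\medskip
\noindent\textbf{Question 5.1.} Is the range of $\St$ a real algebraic subset of $\R^d$? Does it carry an analytic universal family?

\medskip
\noindent\textbf{Question 5.2.} Which singularities can this range have?

\end{document}
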